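\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ee}{e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Lc}{\mathcal L}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title{Exotic Quantum Cluster Structures on Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that the Belavin--Drinfeld Poisson brackets on a simple Lie group come from cluster structures. These brackets were quantized by Etingof, Schedler and Schiffmann. This paper proves a quantum version of the conjecture in all Lie types. For every aperiodic Belavin--Drinfeld pair, the quantized coordinate ring is a quantum upper cluster algebra with an explicit initial seed.

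For a periodic pair, it is the subalgebra of a quantum cluster Poisson algebra fixed by explicit reflections, one for each cycle, provided that no cycle contains two adjacent simple roots. This covers all the Hopf algebras of Etingof, Schedler and Schiffmann outside type $A$, and all the oriented ones in type $A$.
\end{abstract}

\maketitle

\section{Introduction}

The coordinate ring of a simply connected simple complex Lie group $G$ carries a cluster structure whose clusters are log canonical for the standard Poisson--Lie bracket \cite{BFZ,GSV12}. That bracket is only the first in the list of Belavin and Drinfeld (BD) \cite{BD}. Gekhtman, Shapiro and Vainshtein conjectured in \cite{GSV12} that every other class in the list has an ``exotic'' cluster structure of its own, with upper cluster algebra $\mathcal O(G)$. They later extended the conjecture to brackets defined by a pair of BD triples, one for each side of the group.

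For $SL_n$ the conjecture was proved in the Cremmer--Gervais case \cite{GSVcg}, for triples of minimal size \cite{E1,E2}, and then for all aperiodic pairs \cite{GSVple,GSVuni}. Eisner and Stella \cite{ES} constructed seeds for aperiodic pairs in every type, and proved that they give complete cluster structures on $Sp_{2n}$. For periodic pairs one expects generalized cluster structures, and examples are known on $GL_n$ \cite{GSVple,GSV26}.

A compatible Poisson bracket is the first order part of a quantum cluster structure \cite{BZ}. The standard quantized coordinate ring $\mathcal O_q(G)$ is a quantum upper cluster algebra, by the work of Goodearl--Yakimov \cite{GY} and Qin--Yakimov \cite{QY}. The BD brackets were quantized by Etingof, Schedler and Schiffmann \cite{ESS}, and this gives an algebra $A_T$ for each pair $T$. The natural question is whether these algebras are quantum cluster algebras too. We know of no previous answer for a nontrivial pair.

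This paper answers the question for all $G$. If $T$ is aperiodic, then $A_T$ is a quantum upper cluster algebra (Theorem~\ref{thm:main}). If $T$ has cycles, the same construction gives a quantum cluster Poisson algebra. Each cycle defines a reflection, and $A_T$ is the subalgebra fixed by these reflections (Theorem~\ref{thm:periodic}). The periodic case cannot be avoided: when $w_0=-1$, every nontrivial pair that defines a Hopf algebra is periodic. Theorem~\ref{thm:periodic} assumes that no cycle contains two adjacent nodes. For the remaining pairs we prove only that $A_T$ embeds in the cluster Poisson algebra.

The main tool is a homomorphism from $A_T$ to a localization of a multiparameter form of $\mathcal O_q(G)$. It quantizes the rational Poisson map of \cite{GSVuni}, and our initial cluster variables are quantum versions of those in \cite{GSVuni,ES}. The reflections are modelled on the Weyl group actions of \cite{GS,ILP}. The description of $A_T$ by invariants parallels Shen's description of $U_q(\g)$ \cite{Sh}.

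\section{Background}

\subsection{Cluster structures}

Let $\Bbbk$ be an algebraic closure of $\mathbb C(q)$, with a compatible choice of rational powers of $q$. Write $[x]_+=\max(x,0)$. We describe seeds in the lattice language of \cite{FG}.

A \emph{toric frame} in a skew field $\F$ consists of a lattice $M$, a skew-symmetric form $\Lambda:M\times M\to\mathbb Q$, and linearly independent elements $X^m$, $m\in M$, with
\[
X^mX^{m'}=q^{\Lambda(m,m')/2}X^{m+m'},
\]
whose span $\T$ has $\F$ as its skew field of fractions. A functional $v\in M^*=\Hom(M,\mathbb Z)$ defines a valuation $v$ on $\F$. Its value on an element of $\T$ is the minimum of $v$ over the exponents.

A \emph{seed} $\Sigma$ is a toric frame together with functionals $v_i\in M^*$, indexed by mutable and frozen vertices, and linearly independent vectors $p_k\in M$, indexed by the mutable vertices, such that
\[
\Lambda(p_k,\cdot)=d_kv_k,\qquad d_k>0.
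\]
We call $\Sigma$ \emph{ordinary} if the $v_i$ form a basis of $M^*$. It is then a quantum seed in the sense of \cite{BZ}. Its cluster variables are the monomials of the dual basis, and its extended exchange matrix is $(v_i(p_k))$, which has full rank. In general $\Sigma$ is a seed of a quantum cluster Poisson variety.

\emph{Mutation} in direction $k$ keeps $M$ and $\Lambda$. The new frame is
\[
X'^m=X^m\prod_{j=1}^{n}\bigl(1+q^{(1/2-j)d_k}X^{p_k}\bigr),\qquad X'^{-m}=(X'^m)^{-1}\qquad(v_k(m)=-n\le0).
\]
In particular, $X'^m=X^m$ if $v_k(m)=0$, and
\begin{equation}\label{eq:frame}
X'^m=X^m+X^{m+p_k}\ \text{ if }v_k(m)=-1,\qquad X^m=X'^m+X'^{m+p_k}\ \text{ if }v_k(m)=1.
\end{equation}
The new vectors and functionals are $p_k'=-p_k$, $v_k'=-v_k$ and, for $l,i\ne k$,
\begin{equation}\label{eq:mut}
p_l'=p_l+[v_k(p_l)]_+p_k,\qquad v_i'=v_i+[-v_i(p_k)]_+v_k.
\end{equation}

\begin{lem}\label{lem:val}
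The valuation defined by $v\in M^*$ in the frame $X$ is the valuation defined by $v+[-v(p_k)]_+v_k$ in the frame $X'$.
\end{lem}
\begin{proof}
If $v(p_k)=0$, then $X'^m$ is $v$-homogeneous of degree $v(m)$. Otherwise its $v$-lowest term is a multiple of $X^m$ if $v(p_k)>0$, and of $X^{m-v_k(m)p_k}$ if $v(p_k)<0$. In each case the lowest terms for distinct $m$ are linearly independent.
\end{proof}

So the frozen valuations do not depend on the seed. The \emph{upper cluster algebra} $\U(\Sigma)$ consists of the elements $f$ that lie in the torus of every seed mutation equivalent to $\Sigma$ and satisfy $v_j(f)\ge0$ for all frozen $j$. Thus frozen variables are not inverted. If $\Sigma$ is not ordinary, we also call $\U(\Sigma)$ a \emph{cluster Poisson algebra}.

\begin{prop}\label{prop:upper}
\textup{(i)} An element lies in all the tori of the mutation class of $\Sigma$ if and only if it lies in $\T$ and in the tori of the seeds adjacent to $\Sigma$.

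\textup{(ii)} Let $\T'$ be the adjacent torus in direction $k$. Write $\T=\bigoplus_n\T_n$ for the grading by $v_k$, and let $\xi=X^m+X^{m+p_k}$ with $v_k(m)=-1$. Then
\[
\T\cap\T'=\bigoplus_{n\ge0}\T_n\oplus\bigoplus_{n>0}\T_0\,\xi^n.
\]
\end{prop}
\begin{proof}
For ordinary seeds this is \cite[Theorem 5.1 and its proof]{BZ}. In general, add to $M$ a generator $g_k$ for each mutable $k$, and extend $\Lambda$ so that $\Lambda(p_k,g_l)=d_k\delta_{kl}$. This is possible because the $p_k$ are independent. The extended mutable functionals are part of a basis. Apply the ordinary case and take the degree zero part for the grading by the new generators.
\end{proof}

\subsection{The standard structure}

Let $G$ be a connected, simply connected simple complex Lie group, with Lie algebra $\g$ and longest Weyl group element $w_0$. We treat the two sides of $G$ together. Let $I=I^r\sqcup I^c$ be the Dynkin diagram of $\g\oplus\g$; the superscripts stand for rows and columns. Let $P$ be its weight lattice, $\alpha_i$ and $\omega_i$ the simple roots and fundamental weights, and $d_i=(\alpha_i,\alpha_i)$, equal to $2$ for short roots. For $i\in I$, let $\bar\imath$ be the node of the \emph{other} copy that corresponds to $-w_0\alpha_i$. The weight of a vector $f$ is denoted $|f|$.

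Take $U_q(\g\oplus\g)$ with the coproduct $\Delta\mathsf e_i=\mathsf e_i\otimes\mathsf k_i+1\otimes\mathsf e_i$, $\Delta\mathsf f_i=\mathsf f_i\otimes1+\mathsf k_i^{-1}\otimes\mathsf f_i$. The ring $\mathcal O_q(G)$ is a module algebra over it. One copy acts by the left regular action, and the other by the right regular action composed with the antipode and the Chevalley involution. As a module,
\[
\mathcal O_q(G)=\bigoplus_\lambda A(\lambda),\qquad A(\lambda)=V(\lambda)\boxtimes V(\lambda),
\]
where $\lambda$ runs over the dominant weights of $\g$, and $A(\lambda)A(\lambda')\subset\bigoplus_{\nu\le\lambda+\lambda'}A(\nu)$. The quantum minor $\Delta_{u\omega,u'\omega}\in A(\omega)$ is the product of two extremal vectors. Put
\[
D_i=\Delta_{\omega_i,w_0\omega_i}\quad(i\in I^r),\qquad D_i=\Delta_{w_0\omega_i,\omega_i}\quad(i\in I^c).
\]
We use two standard facts \cite[Ch.~9]{Jo}. First, $D_if=q^{\kappa}fD_i$ for every weight vector $f$, with $\kappa$ linear in $|f|$. Second,
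\begin{equation}\label{eq:top}
\text{the component of $fD_i$ in $A(\lambda+\omega_i)$ is nonzero for $0\ne f\in A(\lambda)$.}
\end{equation}
Indeed, this map is a tensor product of two multiplication maps in the domain $\bigoplus_\lambda V(\lambda)$.

A \emph{chain} is a sequence of pairs $(u,u')$ of Weyl group elements from $(1,w_0)$ to $(w_0,1)$. Each step multiplies one of the two on the right by a simple reflection, making $u$ longer or $u'$ shorter. Berenstein and Zelevinsky \cite{BZ} attach to a chain an ordinary seed, which we call a \emph{word seed}. Its cluster variables are the minors $\Delta_{u\omega,u'\omega}$, with $(u,u')$ in the chain and $\omega$ fundamental. Its vectors $p_k$ have weight zero. Its frozen variables are the $D_i$, and we write $\ord_i$ for their valuations.

\begin{thm}[{\cite[Theorems A and B]{QY}}]\label{thm:QY}
All word seeds are mutation equivalent, and $\mathcal O_q(G)=\U(\Sigma)$ for each word seed $\Sigma$.
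\end{thm}

\subsection{Belavin--Drinfeld pairs and their quantization}\label{sub:BD}

A \emph{BD pair} $T=(\Gamma_1,\Gamma_2,\gamma)$ consists of two subsets of $I$ and an isometry $\gamma:\Gamma_1\to\Gamma_2$ that preserves each copy and has no periodic points. It amounts to two BD triples $T^r,T^c$ for $\g$. The weights
\[
\eta_a=\alpha_{\gamma a}-\alpha_a,\qquad a\in\Gamma_1,
\]
are linearly independent. Define an injection $\sigma:\Gamma_1\to I$ by $\sigma a=\overline{\gamma a}$. The \emph{cycles} of $T$ are the cycles of $\sigma$, and $T$ is \emph{aperiodic} if it has none. This is the condition of \cite{GSVple,GSVuni}, written in terms of one map.

Fix a rational bilinear form $r_0$ on $P$, with the two copies orthogonal, that solves the BD equations
\[
r_0(\lambda,\nu)+r_0(\nu,\lambda)=(\lambda,\nu),\qquad r_0(\alpha_{\gamma a},\nu)+r_0(\nu,\alpha_a)=0\quad(a\in\Gamma_1).
\]
Rational solutions exist by \cite{BD}. Put $\chi=q^{2r_0}$ and $\theta=2r_0-(\ ,\ )$.

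Let $A$ be $\mathcal O_q(G)$ with the product of weight vectors $f,g$ multiplied by $q^{-\theta(|f|,|g|)/2}$. From now on $fg$ means the product in $A$. Since the $p_k$ have weight zero, this changes the form $\Lambda$ of a word seed and nothing else, and Theorem~\ref{thm:QY} holds for $A$. Let $\Lc=A[D_i^{-1}:i\in I]$, and let $\F$ be the skew field of fractions.

On weight vectors define
\begin{align*}
E_if&=q^{\theta(\alpha_i,|f|)/2}\mathsf e_if,& F_if&=(q^{d_i/2}-q^{-d_i/2})\,q^{\theta(\alpha_i,|f|)/2}\mathsf f_if,\\
K_\beta f&=\chi(\beta,|f|)f,& L_\beta f&=\chi(|f|,\beta)^{-1}f,
\end{align*}
and write $K_i,L_i$ when $\beta=\alpha_i$. These operators generate a multiparameter quantum group $U$. The algebra $A$ is a module algebra over $U$, with
\[
[E_i,F_j]=\delta_{ij}(K_i-L_i),\quad \Delta E_i=E_i\otimes K_i+1\otimes E_i,\quad \Delta F_i=F_i\otimes1+L_i\otimes F_i,
\]
and the action extends to $\F$. The second BD equation says that
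\begin{equation}\label{eq:KL}
K_{\gamma a}=L_a\qquad(a\in\Gamma_1).
\end{equation}

The subalgebras $U^+$ and $U^-$ generated by the $E_i$ and by the $F_i$ are defined by Serre relations that depend only on the numbers $q_{ij}=\chi(\alpha_i,\alpha_j)$. For distinct non-adjacent nodes they read $E_iE_j=q_{ij}E_jE_i$ and $F_iF_j=q_{ji}F_jF_i$. The algebra $U^-$ has skew derivations $\partial_i,\partial_i'$ with $\partial_iF_j=\partial_i'F_j=\delta_{ij}$ and
\[
\partial_i(uu')=\partial_i(u)u'+\chi(|u|,\alpha_i)u\,\partial_i(u'),\qquad
\partial_i'(uu')=u\,\partial_i'(u')+\chi(\alpha_i,|u'|)\partial_i'(u)u'.
\]
Let $\Theta=\sum_xE_x\otimes F_x=1+\sum_iE_i\otimes F_i+\cdots$ be the quasi-$R$-matrix, with $E_x$ of weight $\beta_x$. Put $\Theta[K]=\sum E_x\otimes K_{\beta_x}\otimes F_x$, and define $\Theta[L]$ likewise. Let $\Delta'$ be the homomorphism on $U^+$ with $\Delta'E_i=E_i\otimes L_i+1\otimes E_i$. The standard properties of $\Theta$ \cite[Ch.~4]{Lu} take the form
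\begin{gather}
(\Delta\otimes1)\Theta=\Theta[K]\Theta_{23},\quad(\Delta'\otimes1)\Theta=\Theta_{23}\Theta[L],\quad(1\otimes\Delta)\Theta=\Theta[L]\Theta_{12},\label{eq:Th1}\\
\Theta\,\Delta(u)=\Delta'(u)\,\Theta\qquad(u\in U^+),\label{eq:Th2}\\
(1\otimes\partial_i)\Theta=(E_i\otimes1)\Theta,\qquad(1\otimes\partial_i')\Theta=\Theta(E_i\otimes1).\label{eq:Th3}
\end{gather}

Applying the second BD equation twice gives $q_{\gamma a,\gamma a'}=q_{aa'}$. So $U^+$ has an endomorphism $\gamma$ that sends $E_a$ to $E_{\gamma a}$ for $a\in\Gamma_1$ and the other generators to $0$. Likewise $U^-$ has an endomorphism $\gamma^*$ with $F_{\gamma a}\mapsto F_a$, and $(\gamma\otimes1)\Theta=(1\otimes\gamma^*)\Theta$. Set
\[
\Theta^{(k)}=(\gamma^k\otimes1)\Theta,\qquad J=\Theta^{(1)}\Theta^{(2)}\Theta^{(3)}\cdots.
\]
Only finitely many factors differ from $1$. The \emph{quantized coordinate ring} $A_T$ is the space $A$ with the product
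\[
f*g=\mult\bigl(J(f\otimes g)\bigr).
\]
It is associative by Proposition~\ref{prop:twist}. Replacing $E_i,F_i$ by $\tau_iE_i,\tau_i^{-1}F_i$, with $\tau_i\in\Bbbk^*$, conjugates $J$ by a character of $P$ and does not change $A_T$ up to isomorphism. We fix these scalars in Section~\ref{sec:seed}.

\begin{rem}\label{rem:ESS}
The element $J$ solves $J=(\gamma\otimes1)(\Theta J)$. It is the twist of \cite{ESS}, with the Cartan factors absorbed into the coproduct of $U$. If $R$ is the $R$-matrix of $U$ and $q=e^{\hbar}$, then the flip of $J_{21}^{-1}RJ$ is $1+2\hbar r+O(\hbar^2)$, where
\[
r=r_0+\sum_{\beta>0}e_{-\beta}\otimes e_\beta+\sum_{\beta>0,\ k\ge1}e_{-\beta}\wedge e_{\gamma^k\beta}
\]
is the BD $r$-matrix. So $A_T$ quantizes the bracket attached to the pair.

We say that $T$ is of \emph{Hopf type} if $T^c$ is the inverse of $T^r$ and the two parts of $r_0$ are transposes of each other. Then $A_T$ is isomorphic as an algebra to the Hopf algebra dual to the twisted $U_q(\g)$. Indeed, the twist $(S\otimes S)(J^{-1})$ that deforms that Hopf algebra on the second side is gauge equivalent to $J_{21}$ \cite{AEGN}, and the Chevalley involution takes $J_{21}$ to the twist for $\gamma^{-1}$. The proofs below do not use this remark.
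\end{rem}

\section{Results}

Let $\Sigma$ be a word seed. For a minor $x$ and $b\in I$ put
\[
\varepsilon_b(x)=\max\{n:E_b^nx\ne0\}=\bigl[-2(|x|,\alpha_b)/d_b\bigr]_+.
\]
For $a\in\Gamma_1$ define $v_a\in M^*$ by its values on the cluster variables of $\Sigma$:
\begin{equation}\label{eq:va}
v_a(x)=\ord_a(x)-\varepsilon_{\gamma a}(x).
\end{equation}

\begin{thm}\label{thm:seed}
For each $a\in\Gamma_1$ there is a unique $p_a\in M$ of weight $\eta_a$ with $\Lambda(p_a,\cdot)=d_av_a$. Replacing each frozen functional $\ord_a$, $a\in\Gamma_1$, by the mutable pair $(p_a,v_a)$ gives a seed $\Sigma_T$. The seeds $\Sigma_T$ for all word seeds $\Sigma$ are mutation equivalent.

If $T$ is aperiodic, then $\Sigma_T$ is ordinary and has $|I\setminus\Gamma_1|$ frozen variables. Its cluster variables $\Psi_x$ are indexed by those of $\Sigma$, and up to powers of $q$ they are given recursively by
\[
\Psi_x=x\prod_{a\in\Gamma_1}\Psi_{D_a}^{\,\varepsilon_{\gamma a}(x)}.
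\]
\end{thm}

This is proved in Section~\ref{sec:seed}. The next two theorems are the main results.

\begin{thm}\label{thm:main}
For every $G$ and every BD pair $T$ there is an injective homomorphism
\[
\varphi:A_T\longrightarrow\U(\Sigma_T).
\]
It is an isomorphism if and only if $T$ is aperiodic. In particular, for every aperiodic pair, $A_T$ is a quantum upper cluster algebra.
\end{thm}

To each cycle $C$ that contains no two adjacent nodes, Section~\ref{sec:refl} attaches an involution $s_C$ of $\F$. In the frame of a suitable seed it acts on the exponents by a linear reflection.

\begin{thm}\label{thm:periodic}
If no cycle of $T$ contains two adjacent nodes, then
\[
\varphi(A_T)=\{f\in\U(\Sigma_T):\ s_Cf=f\text{ for every cycle }C\}.
\]
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:periodic}]
Proposition~\ref{prop:phi} constructs an injective homomorphism $\varphi:A_T\to\Lc$. By Proposition~\ref{prop:into}, its image lies in $\U(\Sigma_T)$ and is fixed by the $s_C$. Proposition~\ref{prop:onto} gives the reverse inclusion in Theorem~\ref{thm:periodic}, which includes the aperiodic case.

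Suppose that $T$ has a cycle $C$, and let $N=\prod_{a\in C}D_a$. All the functionals of $\Sigma_T$ vanish on $N$, so $N^{-1}\in\U(\Sigma_T)$. By Proposition~\ref{prop:phi}, every weight vector in $\varphi(A_T)$ belongs to $A$. Hence $N^{-1}\notin\varphi(A_T)$.
\end{proof}

\begin{cor}
Let $T$ be aperiodic.
\begin{enumerate}
\item $A_T$ is an Ore domain, and its skew field of fractions is that of a quantum torus in $\dim G$ variables. So the quantum Gelfand--Kirillov property holds for $A_T$.
\item The center of $A_T$ is spanned by the monomials in the frozen variables whose exponents are nonnegative and lie in $\ker\Lambda$.
\item Every cluster variable is homogeneous for the grading of $A_T$ by $P/\sum_a\mathbb Z\eta_a$.
\end{enumerate}
\end{cor}
\begin{proof}
The algebra $\U(\Sigma_T)$ contains the $\Psi_x$ and lies in $\T$. This gives (1), and shows that its center is its intersection with the center of $\T$. All mutable functionals vanish on $\ker\Lambda$, which gives (2). For (3), the map $\varphi$ preserves this grading, and all the vectors $p_k$, $p_a$ have degree zero.
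\end{proof}

\begin{prop}
The hypothesis of Theorem~\ref{thm:periodic} holds if $\g$ is of type $A$ and $\gamma$ preserves the orientation of the diagram. It also holds if $\g$ is not of type $A$ and $T$ is of Hopf type.
\end{prop}
\begin{proof}
The map $\sigma^2$ is an automorphism of the forest formed by the periodic nodes of $I^r$. If a cycle contains adjacent nodes, then some power of $\sigma^2$ reverses an edge. In the first case this is impossible, since $\sigma^2$ preserves the orientation.

In the second case $\sigma^2$ is the product of the involutions $\iota_1=-w_0$ and $\iota_2=\gamma^{-1}\iota_1\gamma$ of this forest, and neither of them reverses an edge. A subgroup of a dihedral group that contains a reflection is generated by its reflections. So no edge in the $\langle\iota_1,\iota_2\rangle$-orbit of a reversed edge is fixed by $\iota_1$ or $\iota_2$. Let $Y$ be the union of this orbit. Then $Y$ and $\gamma Y$ are both $\iota_1$-stable unions of edges moved by $\iota_1$. There is at most one such nonempty set in type $D$. In type $E_6$ there are three, of types $2A_2$, $A_3$ and $A_5$, and in the other types there are none. Hence $\gamma Y=Y$, but $\gamma$ has no periodic points.
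\end{proof}

\section{The homomorphism $\varphi$}

\begin{prop}\label{prop:twist}
$(1\otimes\Delta)(J)\,J_{23}=(\Delta\otimes1)(J)\,J_{12}$.
\end{prop}
\begin{proof}
This is due to \cite{ESS}; we include a short proof in our conventions. For $1\le j\le k$ put
\[
\Theta^{k,j}=\sum_x\gamma^k(E_x)\otimes K_{\gamma^j\beta_x}\otimes F_x,
\]
summed over the $x$ with $\gamma^k(E_x)\ne0$. Apply $\gamma^{*k}$ to the third factor of the first identity in \eqref{eq:Th1}, and $\gamma^k$ to the first factor of the last one. Using \eqref{eq:KL},
\[
(\Delta\otimes1)\Theta^{(k)}=\Theta^{k,k}\Theta^{(k)}_{23},\qquad(1\otimes\Delta)\Theta^{(k)}=\Theta^{k,1}\Theta^{(k)}_{12}.
\]
By \eqref{eq:Th2}, $\Theta_{12}\,(\Delta\otimes1)\Theta^{(j)}=(\Delta'\otimes1)(\Theta^{(j)})\,\Theta_{12}$. Expand both sides by \eqref{eq:Th1} and apply $\gamma^k$, $k\ge1$, to the first factor. With \eqref{eq:KL} this gives
\[
\Theta^{(k)}_{12}\Theta^{j+k,j}\cdot\Theta^{(j)}_{23}=\Theta^{(j)}_{23}\cdot\Theta^{j+k,j+1}\Theta^{(k)}_{12}.
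\]
Now put
\[
Q_j=\prod_{k\ge1}\bigl(\Theta^{j+k-1,j}\Theta^{(k)}_{12}\bigr)=\Theta^{j,j}\prod_{k\ge1}\bigl(\Theta^{(k)}_{12}\Theta^{j+k,j}\bigr),
\]
with $k$ increasing from left to right. The identities above give $Q_j\Theta^{(j)}_{23}=(\Delta\otimes1)(\Theta^{(j)})\,Q_{j+1}$. Finally, $Q_1=(1\otimes\Delta)J$, and $Q_j=J_{12}$ for large $j$.
\end{proof}

The element $E_iF_iD_i=(K_i-L_i)D_i$ is a nonzero multiple of $D_i$. Put
\[
W_i=(E_iF_iD_i)^{-1}F_iD_i\in\Lc.
\]
It has weight $-\alpha_i$. For $j$ in the same copy as $i$ we have $E_jW_i=\delta_{ij}$. For $j$ in the other copy we have $F_jW_i=0$, and $E_jW_i=0$ unless $j=\bar\imath$.

\begin{lem}\label{lem:mu}
\textup{(i)} $F_if=W_if-L_i(f)W_i$ for all $f\in\F$. In particular,
\begin{equation}\label{eq:WD}
W_iD_j=q^{d_i\delta_{ij}}L_i(D_j)W_i.
\end{equation}
\textup{(ii)} There is a homomorphism $\mu:U^-\to\Lc$ with $\mu(F_i)=W_i$.

\textup{(iii)} If $u\in U^-$ belongs to the same copy as $i$, then
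\[
E_i\mu(u)=\mu(\partial_i'u),\qquad E_{\bar\imath}\,\mu(u)=E_{\bar\imath}(W_i)\,\mu(\partial_iu).
\]
\end{lem}
\begin{proof}
(i) Apply $F_i$ to the relation $D_if=q^\kappa fD_i$. Use the same relation for $F_if$ to move $D_i$ to the left, and multiply by $D_i^{-1}$. The result is $W_if-L_i(f)W_i=\tau F_if$, with a scalar $\tau$ independent of $f$. Since $E_iW_i=1$, the commutator of $E_i$ with the operator on the left is $K_i-L_i$. Hence $\tau=1$. Formula \eqref{eq:WD} follows from $F_iD_j=0$ for $j\ne i$ and from $F_iD_i=(K_i-L_i)(D_i)W_i$.

(ii) By (i), the $W_i$ from different copies commute, so consider $I^r$. Define $\mu$ on the free algebra in the $F_i$, $i\in I^r$. The Leibniz rule gives $E_i\mu=\mu\partial_i'$, and the ideal of relations is stable under the $\partial_i'$. Let $u$ be a homogeneous relation of minimal degree with $\mu(u)\ne0$, of weight $-\beta$. For large $n$, the element $\mu(u)\prod_{i\in I^r}D_i^n$ lies in $A$. It is a highest weight vector for the first copy and a lowest weight vector for the second. Such vectors have weights of the form $(\lambda,w_0\lambda)$, which forces $\beta=0$, a contradiction.

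(iii) The first formula was just proved. Let $N=E_{\bar\imath}W_i$. By (i), the relation $[E_{\bar\imath},F_i]=0$ means that $NK_{\bar\imath}(f)=L_i(f)N$ for all $f$. The second formula follows from this and the Leibniz rule.
\end{proof}

Write $J=\sum J'\otimes J''$, and define
\begin{equation}\label{eq:phi}
\varphi(f)=\sum(J'f)\,\mu(J''),\qquad f\in A.
\end{equation}
The sum is finite.

\begin{prop}\label{prop:phi}
The map $\varphi:A_T\to\Lc$ is an injective homomorphism, and $\ord_j\varphi(f)\ge0$ for $j\notin\Gamma_1$. If $f$ is a weight vector, then $\varphi(f)-f$ is a sum of vectors of weights $|f|+\sum_an_a\eta_a$, with $n_a\ge0$ not all zero.
\end{prop}
\begin{proof}
Lemma~\ref{lem:mu}(i) gives $\mu(u)g=\sum(u_{(1)}g)\,\mu(u_{(2)})$ for $u\in U^-$, where $\Delta u=\sum u_{(1)}\otimes u_{(2)}$. So $\varphi(f)\varphi(g)$ is the image of $(1\otimes\Delta)(J)J_{23}$ under the map
\[
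u\otimes u'\otimes u''\mapsto(uf)(u'g)\,\mu(u'').
\]
The image of $(\Delta\otimes1)(J)J_{12}$ is $\varphi(f*g)$. They are equal by Proposition~\ref{prop:twist}.

Only the $F_a$ with $a\in\Gamma_1$ occur in $J''$, which gives the statement on $\ord_j$. A term of $\Theta^{(k)}$ has weight $\gamma^k\beta-\beta=\sum_{j<k}(\gamma^{j+1}\beta-\gamma^j\beta)$. This gives the last statement, and hence injectivity.
\end{proof}

\section{Construction of an initial seed}\label{sec:seed}

Let $B\subset I$ be a set of pairwise non-adjacent nodes. A word seed is \emph{adapted} to $B$ if, for each $b\in B$, the element $E_bD_{\bar b}$ is a multiple of a cluster variable and $E_b$ kills every cluster variable other than $D_{\bar b}$.

\begin{lem}
A word seed adapted to $B$ exists.
\end{lem}
\begin{proof}
Take a chain that first moves $u'$ from $w_0$ to $1$ and then moves $u$ from $1$ to $w_0$. Let $w_B$ be the product of the commuting reflections $s_b$, $b\in B\cap I^r$, and let the second half pass through $(w_Bw_0,1)$. Up to that point $u^{-1}\alpha_b>0$ for $b\in B\cap I^r$, so $E_b$ kills $\Delta_{u\omega,u'\omega}$. The minors at that point include multiples of the $E_bD_{\bar b}$. The remaining steps add only the variables $D_{\bar b}$, and $E_{b'}D_{\bar b}=0$ for $b'\ne b$. Treat the first half in the same way, reading it backwards.
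\end{proof}

Fix a seed adapted to $B$. Let $\T^0\subset\T$ be the subtorus generated by the cluster variables other than the $D_{\bar b}$, $b\in B$. Each $E_bD_{\bar b}$ is killed by all $E_{b'}$, $b'\in B$, so it lies in $\T^0$. The element
\[
c_b=(E_bD_{\bar b})^{-1}D_{\bar b}
\]
is a multiple of a monomial. It has weight $-\alpha_b$, and $E_{b'}c_b=\delta_{bb'}$ for $b'\in B$.

Put $t=q^{-d_b}$ and $(n)=(1-t^n)/(1-t)$. If $f\in\T$ does not involve $D_{\bar b}$, then $E_b(fc_b^n)=(n)fc_b^{n-1}$. So these $f$ form the kernel of $E_b$, and $E_b$ is locally nilpotent exactly on the polynomials in $c_b$ over this kernel. Let $\pi_b$ be the homomorphism that takes such a polynomial to its constant term. We obtain the Taylor formula (compare \cite{BS})
\begin{equation}\label{eq:taylor}
f=\sum_{n\ge0}\pi_b(E_b^nf)\,\frac{c_b^n}{(n)!}.
\end{equation}
If $x$ is a monomial killed by $E_b$, then applying $E_b$ to the proportional elements $c_bx$ and $xc_b$ shows that $c_bx=K_b(x)c_b$. Therefore
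\begin{equation}\label{eq:c}
c_bX^m=q^{d_b\ord_{\bar b}(m)}K_b(X^m)\,c_b\qquad(m\in M).
\end{equation}

\begin{lem}\label{lem:inj}
In a word seed, a vector $m\in\ker\Lambda$ of weight zero is zero.
\end{lem}
\begin{proof}
All mutable functionals vanish on $m$, so $X^m$ is a monomial in the $D_j$. It is central and has weight zero, so \eqref{eq:WD} gives $\ord_i(m)=0$ for all $i$.
\end{proof}

\begin{lem}\label{lem:W}
Let $\bar a\in B$. Then $W_a=w_a+z_a$ if $a\notin B$, and $W_a=c_a+w_a+z_a$ if $a\in B$. Here $w_a\in\T^0$, and $z_a\in\T^0c_{\bar a}^{-1}$ is a nonzero multiple of a monomial. Moreover,
\begin{equation}\label{eq:z}
z_aX^m=q^{d_a\ord_a(m)}L_a(X^m)\,z_a\qquad(m\in M).
\end{equation}
\end{lem}
\begin{proof}
After subtracting $c_a$ if $a\in B$, the element $W_a$ is killed by $E_b$ for all $b\in B\setminus\{\bar a\}$. Since $E_{\bar a}^2F_aD_a=0$, it has degrees $0$ and $-1$ in $D_a$. This gives the decomposition.

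If $z_a=0$, then $W_a\in A$. But $W_a$ is a lowest weight vector of weight zero for the copy not containing $a$. It would then be constant, which it is not.

For a cluster variable $x\ne D_a$, the element $W_ax-L_a(x)W_a=F_ax$ has no pole in $D_a$. Hence $z_ax=L_a(x)z_a$. Together with \eqref{eq:WD} for $x=D_a$, this proves \eqref{eq:z}. All the monomials of $z_a$ satisfy \eqref{eq:z} and have the same weight. By Lemma~\ref{lem:inj} there is only one.
\end{proof}

Divide $\Gamma_1$ into \emph{blocks}. Each cycle with no two adjacent nodes is a block, and every other node is a block by itself. For a block $S$, the set $B=\gamma S\cup\bar S$ consists of pairwise non-adjacent nodes: if $S$ is a cycle then $\gamma S=\bar S$, and otherwise $B$ has one node in each copy. Fix a word seed $\Sigma(S)$ adapted to $B$.

For $a\in S$, let $g_a$ and $g_a+p_a$ be the exponents of $c_{\gamma a}$ and $z_a$ in $\Sigma(S)$. The rescaling described in Section~\ref{sub:BD} divides $c_i$ and $z_i$ by $\tau_i$. Since $\gamma$ has no periodic points, we can choose the $\tau_i$ so that $c_{\gamma a}$ and $z_a$ have the same scalar coefficient for every $a\in\Gamma_1$. Then
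\begin{equation}\label{eq:xi}
\xi_a:=c_{\gamma a}+z_a\in\Bbbk^*\bigl(X^{g_a}+X^{g_a+p_a}\bigr).
\end{equation}
The vector $p_a$ has weight $\eta_a$. By \eqref{eq:KL}, \eqref{eq:c} and \eqref{eq:z},
\begin{equation}\label{eq:pa}
\Lambda(p_a,\cdot)=d_av_a,\qquad v_a=\ord_a-\ord_{\sigma a}.
\end{equation}
This $v_a$ agrees with \eqref{eq:va} in the seed $\Sigma(S)$, and $v_a(g_a)=-1$.

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
Let $a\in S$ and $b=\gamma a$. Regard $v_a$ as the valuation on $\F$ defined by \eqref{eq:pa} in $\Sigma(S)$. We claim that \eqref{eq:va} holds for every minor $x$ of a fundamental representation.

First, $\ord_ax=0$ unless $x=D_a$. Indeed, otherwise $x=gD_a$ with $g\in A$, and $g$ is constant by \eqref{eq:top}. Now let $\varepsilon=\varepsilon_b(x)$, and expand $x$ by \eqref{eq:taylor}. The term with index $n$ has $v_a\ge-n$. The last coefficient, $E_b^\varepsilon x$, is a multiple of a minor. If $\varepsilon>0$, this minor is not $D_a$, because its weight pairs positively with $\alpha_b$. So $v_a(x)=-\varepsilon$. If $\varepsilon=0$, then $v_a(x)=\ord_ax$. This proves the claim.

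By Theorem~\ref{thm:QY}, a sequence of mutations leads from $\Sigma(S)$ to $\Sigma$. Carry the pair $(p_a,v_a)$ along it by the rule \eqref{eq:mut}. This preserves the weight of $p_a$ and the relation $\Lambda(p_a,\cdot)=d_av_a$. By Lemma~\ref{lem:val} and the claim, the resulting functional is \eqref{eq:va}. So $p_a$ exists, and it is unique by Lemma~\ref{lem:inj}. The old vectors $p_k$ have weight zero and the $\eta_a$ are independent, so $\Sigma_T$ is a seed. The same argument shows that a sequence of mutations between two word seeds also connects the corresponding seeds $\Sigma_T$.

On the frozen variables, $\varepsilon_{\gamma a}(D_j)=\delta_{j,\sigma a}$. So $v_a\equiv\ord_a-\ord_{\sigma a}$ modulo the old mutable functionals. If $T$ is aperiodic, the functionals of $\Sigma_T$ are therefore obtained from those of $\Sigma$ by a unitriangular change of basis. Expanding the exponent of $x$ in the new dual basis gives the formula for $\Psi_x$.
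\end{proof}

\begin{rem}
Let $\Gamma_1=\{a\}$ and $b=\gamma a$. Then $\varphi(f)=\sum_n(E_b^nf)W_a^n/(n)!$. If $\varepsilon_b(x)=1$, then $\varphi^{-1}(\Psi_x)$ is a linear combination of $x*D_a$ and $(E_bx)*(F_aD_a)$. For $SL_n$ these are $q$-analogues of the two-term determinants of \cite{E1,E2}.
\end{rem}

\section{The reflections}\label{sec:refl}

Let $C=\{a_j:j\in\mathbb Z/n\}$ be a cycle with no two adjacent nodes, numbered so that $\sigma a_j=a_{j+1}$. Work in the seed $\Sigma(C)_T$. Write $g_j,p_j$ for $g_{a_j},p_{a_j}$, let $d$ be the common value of the $d_{a_j}$, and let $o_j\in M^*$ be the functional $\ord_{a_{j+1}}$. By Lemma~\ref{lem:W} and \eqref{eq:pa},
\begin{equation}\label{eq:cyc}
o_i(g_j)=\delta_{ij},\qquad o_i(p_j)=-\delta_{ij}-\delta_{i,j-1},\qquad\Lambda(p_j,\cdot)=d\,(o_{j-1}-o_j).
\end{equation}
Let $R_C$ be the algebra generated by $\T^0$ and the $\xi_{a_j}$. Equivalently, it is generated by the monomials on which all $o_j$ vanish and by the binomials $X^{g_j}+X^{g_j+p_j}$.

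Mutate at $a_1,\dots,a_{n-1}$, in this order, and call the resulting frame $X_*$. By \eqref{eq:mut}, the $k$-th mutation uses the vector $p_1+\dots+p_k$ and the functional $o_0-o_k$. The vector $\kappa=\sum_jp_j$ lies in $\ker\Lambda$, and $o_0(\kappa)=-2$. Hence
\[
s_C(X_*^m)=X_*^{\,m+o_0(m)\kappa}
\]
defines an involutive automorphism of $\F$.

\begin{prop}\label{prop:refl}
\textup{(i)} The involution $s_C$ fixes $R_C$ pointwise.

\textup{(ii)} In the frame $X_*$, the valuation $\ord_{a_0}$ is given by the functional $o_0$.
\end{prop}
\begin{proof}
(i) Consider any data $(X,g_j,p_j,o_j)$ that satisfy \eqref{eq:cyc} with $n\ge2$, and the algebra $R$ generated by the corresponding monomials and binomials $\xi_j=X^{g_j}+X^{g_j+p_j}$. Mutate the frame at $p_1$, drop the index $1$, and replace $p_2$ by $p_1+p_2$. The new data satisfy \eqref{eq:cyc} for a cycle of length $n-1$. We claim that the new algebra $R'$ contains $R$.

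The mutation uses the functional $o_0-o_1$. So the monomial generators of $R$ are unchanged, and so are the $\xi_j$ with $j\ne0,1,2$. By \eqref{eq:frame}, $\xi_1=X'^{g_1}$. If $n>2$, then
\[
\xi_0=\xi_0'+X'^{g_0+p_1},\qquad\xi_2=\xi_2'+X'^{g_2+p_2}.
\]
If $n=2$, then
\[
\xi_0=\bigl(X'^{g_0}+X'^{g_0+p_0+p_1}\bigr)+X'^{g_0+p_0}+X'^{g_0+p_1},
\]
and the bracket is $\xi_0'$. All the $o_i$ with $i\ne1$ vanish on $g_1$ and on the exponents of the additional monomials. This proves the claim.

After $n-1$ steps, $R_C$ lies in the algebra generated by $X_*^{g_0}+X_*^{g_0+\kappa}$ and the $X_*^m$ with $o_0(m)=0$. These are fixed by $s_C$.

(ii) Initially $\ord_{a_0}=o_{n-1}$. It vanishes on $p_1+\dots+p_k$ for $k<n-1$, and equals $-1$ for $k=n-1$. By Lemma~\ref{lem:val} it changes only at the last step, and becomes $o_{n-1}+(o_0-o_{n-1})=o_0$.
\end{proof}

\section{The natural isomorphism}

For $\Gamma\subset\Gamma_1$, let $\U_\Gamma$ be the upper cluster algebra of the seed obtained from $\Sigma$ by unfreezing only the nodes $a\in\Gamma$, as in Theorem~\ref{thm:seed}. Thus $\U_\varnothing=A$ and $\U_{\Gamma_1}=\U(\Sigma_T)$. For $a$ in a block $S$, let $R_a$ be the intersection of the torus of $\Sigma(S)$ with its mutation at $a$. By Proposition~\ref{prop:upper}(ii) and \eqref{eq:xi}, it is generated by $\xi_a$ and the monomials with $v_a\ge0$.

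\begin{lem}\label{lem:UG}
$\U_\Gamma$ consists of the $f\in\Lc$ such that $f\in R_a$ for $a\in\Gamma$ and $\ord_jf\ge0$ for $j\in I\setminus\Gamma$.
\end{lem}
\begin{proof}
Apply Proposition~\ref{prop:upper}(i). The old directions give the condition $f\in\Lc$, and each $a\in\Gamma$ gives one more torus. Now apply the same proposition to the seed in which only $a$ is unfrozen. It shows that the intersection of $\Lc$ with this torus is the same for all word seeds. So it equals $\Lc\cap R_a$.
\end{proof}

\subsection{The image of $\varphi$}

For $Z\in\Hom(A,\F)$ and a formal sum $Y=\sum u\otimes h\in U^+\widehat\otimes\,\F$, define $(ZY)(f)=\sum Z(uf)h$. This is a right action. The \emph{entries} of $Y$ are its coefficients $h$ with respect to a homogeneous basis of $U^+$, and $\gamma$ acts on $Y$ through the first factor. Write $\Theta=\Theta^r\Theta^c$ according to the two copies, and put
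\[
\mathbf n=(1\otimes\mu)\Theta^r,\qquad\mathbf H^r=\gamma(\mathbf n)\gamma^2(\mathbf n)\cdots.
\]
Define $\mathbf H^c$ in the same way. If $\iota:A\to\F$ is the inclusion, then \eqref{eq:phi} reads $\varphi=\iota\,\mathbf H^r\mathbf H^c$.

Fix a block $S$ and work in $\Sigma(S)$. All the nodes of $S$ and $B$ have the same length $d$. With $t=q^{-d}$, put $\ee(x)=\sum_nx^n/(n)!$. Then
\begin{equation}\label{eq:exp}
\ee(x)\ee(y)=\ee(x+y)\ \text{ if }yx=txy,\qquad\ee(tx)=\bigl(1-(1-t)x\bigr)\ee(x).
\end{equation}
By \eqref{eq:c} and the Serre relations, the elements $E_b\otimes c_b$, $b\in B$, commute with each other.

Suppose that $S^r=S\cap I^r$ is nonempty. Then $B\cap I^r=\gamma S^r$ and $B\cap I^c=\overline{S^r}$. Put
\[
\mathbf c^r=\prod_{b\in\gamma S^r}\ee(E_b\otimes c_b),\qquad\pi^r=\prod_{b\in\gamma S^r}\pi_b,\qquad\mathbf Y^r=\mathbf c^r\mathbf H^r.
\]
If $S\cap I^c$ is nonempty, define $\mathbf c^c$, $\pi^c$, $\mathbf Y^c$ symmetrically. The Taylor formula \eqref{eq:taylor} says that $\iota=(\pi^r\iota)\,\mathbf c^r$.

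\begin{lem}\label{lem:Y}
The entries of $\mathbf Y^r$ lie in the algebra generated by the $\xi_a$, $a\in S^r$, and the elements of $\T^0$ that have weight zero for the second copy. The symmetric statement holds for $\mathbf Y^c$.
\end{lem}
\begin{proof}
Let $\Theta_S=\prod_{a\in S^r}\ee(E_a\otimes F_a)$. Its factors commute, so $(1\otimes\partial_a)\Theta_S=(E_a\otimes1)\Theta_S$ for each $a\in S^r$. Write $\Theta^r=\Theta_S\Theta'$. Comparison with \eqref{eq:Th3}, using the Leibniz rule, gives $(1\otimes\partial_a)\Theta'=0$. By Lemma~\ref{lem:mu}(iii), the entries of $\mathbf n'=(1\otimes\mu)\Theta'$ are killed by $E_{\bar a}$ for all $a\in S^r$. They are polynomials in the $c_b$, $b\in\gamma S^r$, because these $E_b$ act on them nilpotently. Hence $\pi^r\mathbf n'$ has entries in $\T^0$, of weight zero for the second copy.

By \eqref{eq:Th3} and Lemma~\ref{lem:mu}(iii), $(1\otimes E_b)\mathbf n=\mathbf n(E_b\otimes1)$ for $b\in I^r$. So \eqref{eq:taylor} gives $\mathbf n=(\pi^r\mathbf n)\,\mathbf c^r$. By Lemma~\ref{lem:W}, this is
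\[
\mathbf n=\mathbf w\,(\pi^r\mathbf n')\,\mathbf c^r,\qquad\mathbf w=\prod_{a\in S^r}\ee\bigl(E_a\otimes(w_a+z_a)\bigr).
\]
For $a,a'\in S^r$, formula \eqref{eq:c} and the second BD equation give
\[
c_{\gamma a}(w_{a'}+z_{a'})=q_{a'a}\,(w_{a'}+z_{a'})\,c_{\gamma a}.
\]
If $a\ne a'$, then $q_{aa'}q_{a'a}=1$, so $E_{\gamma a}\otimes c_{\gamma a}$ commutes with $E_{\gamma a'}\otimes(w_{a'}+z_{a'})$. If $a=a'$, then $q_{aa}=t^{-1}$ and \eqref{eq:exp} applies. Therefore
\[
\mathbf x:=\mathbf c^r\gamma(\mathbf w)=\prod_{a\in S^r}\ee\bigl(E_{\gamma a}\otimes(\xi_a+w_a)\bigr).
\]
Substituting the factorization of $\mathbf n$ in $\mathbf H^r$ and regrouping, we get
\[
\mathbf Y^r=\mathbf x\cdot\gamma(\pi^r\mathbf n')\,\gamma(\mathbf x)\cdot\gamma^2(\pi^r\mathbf n')\,\gamma^2(\mathbf x)\cdots.
\]
Every factor has entries in the required algebra.
\end{proof}

\begin{prop}\label{prop:into}
The image of $\varphi$ lies in $\U(\Sigma_T)$. It is fixed by $s_C$ for every cycle $C$ with no two adjacent nodes.
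\end{prop}
\begin{proof}
By Proposition~\ref{prop:phi} and Lemma~\ref{lem:UG}, the first statement amounts to $\varphi(A)\subset R_a$ for all $a\in\Gamma_1$.

Suppose that $\{a\}$ is a block, say $a\in I^r$, and let $b=\gamma a$. Then $\varphi=(\pi^r\iota)\,\mathbf Y^r\mathbf H^c$. The values of $\pi^r\iota$ do not involve $D_{\bar b}$ and have $\ord_a\ge0$, so they have $v_a\ge0$. The entries of $\mathbf Y^r$ lie in $R_a$ by Lemma~\ref{lem:Y}. The entries of $\mathbf H^c$ are polynomials in the $W_j$, $j\in I^c$. These have $\ord_a\ge0$. They also have degree at most $0$ in $D_{\bar b}$, since $E_bW_j=0$ for $j\ne\bar b$ and $E_b^2F_{\bar b}D_{\bar b}=0$. So $v_a(W_j)\ge0$, and $\varphi(A)\subset R_a$.

Now let the block be a cycle $C$. Then $\iota=(\pi^r\pi^c\iota)\,\mathbf c^c\mathbf c^r$, and so
\[
\varphi=(\pi^r\pi^c\iota)\cdot\mathbf c^c\,\mathbf Y^r(\mathbf c^c)^{-1}\cdot\mathbf Y^c.
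\]
The first factor takes values in $\T^0$, and the last has entries in $R_C$. For the middle factor, it suffices to conjugate the generators listed in Lemma~\ref{lem:Y}. By \eqref{eq:c}, the $c_b$ with $b\in B\cap I^c$ commute with the generators from $\T^0$, with the $c_{\gamma a}$, and with the $z_a$, with the one exception $c_{\bar a}z_a=tz_ac_{\bar a}$. So \eqref{eq:exp} gives
\[
\mathbf c^c\,(1\otimes\xi_a)\,(\mathbf c^c)^{-1}=1\otimes\xi_a-(1-t)\,E_{\bar a}\otimes z_ac_{\bar a},
\]
and $z_ac_{\bar a}\in\T^0$. Thus $\varphi(A)\subset R_C$, which is fixed by $s_C$ by Proposition~\ref{prop:refl}. Finally, $R_C\subset R_a$ for $a\in C$. Indeed, by \eqref{eq:cyc}, every generator of $R_C$ other than $\xi_a$ has $v_a\ge0$.
\end{proof}

\subsection{Lowest components}

Assume from now on that no cycle contains two adjacent nodes. For $\Gamma\subset\Gamma_1$ put
\[
\V_\Gamma=\{f\in\U_\Gamma:\ s_Cf=f\text{ for every cycle }C\subset\Gamma\}.
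\]
For each $a\in\Gamma_1$ choose a linear form $\ell_a:P\to\mathbb Q$ with $\ell_a(\eta_{a'})=\delta_{aa'}$. It defines a grading of $\Lc$.

\begin{lem}\label{lem:low}
Every nonempty $\Gamma\subset\Gamma_1$ contains a node $a$ such that the $\ell_a$-lowest component of each $f\in\V_\Gamma$ lies in $\V_{\Gamma\setminus\{a\}}$.
\end{lem}
\begin{proof}
Let $a\in\Gamma$, and let $f_0$ be the $\ell_a$-lowest component of $f$. The algebras $R_{a'}$, $a'\ne a$, and the conditions $\ord_j\ge0$ are $\ell_a$-homogeneous. The involutions $s_C$ with $a\notin C$ preserve the $\ell_a$-degree. By Lemma~\ref{lem:UG}, it remains to choose $a$ so that $\ord_af_0\ge0$ for all $f$.

\emph{Case 1: there is $a\in\Gamma$ with $\sigma a\notin\Gamma$.} Then $\ord_{\sigma a}f\ge0$. Work in the seed of the block of $a$, where $\ord_a=v_a+\ord_{\sigma a}$ on monomials. Decompose $f$ by the $v_a$-degree. The components of nonnegative degree have $\ord_a\ge0$.

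By Proposition~\ref{prop:upper}(ii), a component of degree $-n<0$ has the form $g\,\xi_a^n$ with $g\in\T_0$. Since $\ord_{\sigma a}\xi_a=0$, we have $\ord_ag=\ord_{\sigma a}g\ge0$. The $\ell_a$-lowest component of $\xi_a$ is $c_{\gamma a}$, and $\ord_ac_{\gamma a}=0$. So the $\ell_a$-lowest component of $g\,\xi_a^n$ has $\ord_a\ge0$. As $f_0$ is a sum of $\ell_a$-lowest components of such pieces, $\ord_af_0\ge0$.

\emph{Case 2: $\sigma$ permutes $\Gamma$.} Choose a cycle $C\subset\Gamma$, and let $a=a_0$ in the notation of Section~\ref{sec:refl}. Since $f\in\U_\Gamma$, it is a Laurent polynomial in the frame $X_*$. The mutations that lead to $X_*$ use vectors of $\ell_a$-degree zero. So the $X_*^m$ are $\ell_a$-homogeneous, of the same degrees as the $X^m$.

The set of exponents of $f$ is invariant under $m\mapsto m+o_0(m)\kappa$, and $\kappa$ has $\ell_a$-degree $1$. Hence $o_0(m)\ge0$ for every exponent $m$ of minimal degree. By Proposition~\ref{prop:refl}(ii), this means that $\ord_af_0\ge0$.
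\end{proof}

\begin{prop}\label{prop:onto}
$\V_{\Gamma_1}=\varphi(A)$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:into}, $\varphi(A)\subset\V_{\Gamma_1}$. Applying Lemma~\ref{lem:low} repeatedly gives an ordering of $\Gamma_1$. Grade $\Lc$ by the tuple $(\ell_a)_{a\in\Gamma_1}$, and order these multidegrees lexicographically. Then the lowest component of every element of $\V_{\Gamma_1}$ lies in $\V_\varnothing=A$. By Proposition~\ref{prop:phi}, if $g\in A$ is homogeneous, then $\varphi(g)$ has lowest component $g$.

We need a bound to ensure that the resulting elimination stops. For $f\in A$, let $\deg f$ be the maximum of $(\lambda,\rho)$ over the nonzero components of $f$ in the spaces $A(\lambda)$, where $\rho$ is the sum of the fundamental weights of $\g$. We have $\deg(fg)\le\deg f+\deg g$, with equality for $g=D_i$ by \eqref{eq:top}. So $\deg$ extends to a filtration of $\Lc$, and passing to a weight component does not increase it. The action of $U$ on $A$ preserves the filtration, and $\deg W_i\le0$. Hence $\deg\varphi(g)\le\deg g$ for $g\in A$.

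Let $f\in\V_{\Gamma_1}$ be nonzero, with $\deg f\le N$, and let $g$ be its lowest component. Then $g$ lies in the finite-dimensional space $A_{\le N}=\{h\in A:\deg h\le N\}$. The element $f-\varphi(g)$ lies in $\V_{\Gamma_1}$ and has $\deg\le N$. Either it is zero, or its lowest component has a larger multidegree than $g$. Only finitely many multidegrees occur in $A_{\le N}$. So repeating this step ends with zero, and $f\in\varphi(A)$.
\end{proof}

\end{document}
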